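\documentclass[final]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\M}{\mathbf M}
\newcommand{\Lip}{\mathbf L}
\newcommand{\Cone}{\mathcal C}
\newcommand{\on}{\mathbin{\llcorner}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\texttt{#1}\par}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{constr}[equation]{Construction}

\begin{document}
\title{Branched rectifiability of normal currents in Euclidean spaces}
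\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simple normal $k$-current in $\R^n$ is a countable sum, without loss of mass, of weighted Lipschitz graphs over one fixed space, an inverse limit of finite branched covers of $\R^k$. Thus the revised form of Morgan's decomposition problem, which Schioppa answered in the negative, has a positive answer for simple currents in every dimension and codimension once surfaces may branch infinitely often. For arbitrary normal currents we prove a decomposition into pieces of cycles with almost constant orientation, and a Rademacher theorem for flat cochains. No density or doubling assumption is made.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}
Normal currents of dimension one are superpositions of curves, and those of codimension one are superpositions of rectifiable hypersurfaces. In the intermediate range there is no such description: Schioppa \cite{Sch16} found a simple normal $k$-current in $\R^{k+2}$ whose support is purely $2$-unrectifiable. His example is a limit of graphs over more and more branched covers of a cube. We show that \emph{every} simple normal current is made of such limits.

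Throughout, $1\le k<n$, and \textbf{flat chain} means real flat chain of finite mass. This class contains the normal currents and their restrictions to Borel sets. A flat chain $T=\xi\|T\|$ is \textbf{simple} if the $k$-vector $\xi(z)$ is simple for $\|T\|$-a.e.~$z$.

Our parameter space is the \textbf{branched solenoid} $\pi:X\to\R^k$, an inverse limit in which all finite rational polyhedral branched covers of $\R^k$ occur (Construction~\ref{constr:X}). It depends only on $k$. It carries a measure $\nu$ and a fundamental cycle $N$, obtained by sharing Lebesgue measure equally among the sheets. By a Lipschitz map on $X$ we mean a limit, in the Lipschitz norm, of Lipschitz maps on the finite covers. An \textbf{$\varepsilon$-Lipschitz graph} is a map $F=O\circ(\pi,f)$, where $O$ is orthogonal and $f:X\to\R^{n-k}$ is $\varepsilon$-Lipschitz. For $\vartheta\in L^1(\nu)$ we set
\[
 \tau_F=\partial_1F\wedge\dots\wedge\partial_kF,\qquad
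 F_\#(\vartheta N)(\omega)=\int_X\vartheta\,\pair{\tau_F}{\omega\circ F}\,d\nu .
\]

\begin{thm}[Branched rectifiability]\label{thm:main}
Let $T$ be a simple flat $k$-chain in $\R^n$ and let $\varepsilon>0$. There are disjoint Borel sets $E_i$ covering $\|T\|$-almost all of $\R^n$, $\varepsilon$-Lipschitz graphs $F_i:X\to\R^n$ and nonnegative $\vartheta_i\in L^1(\nu)$ such that
\begin{equation}\label{eq:main}
 T\on E_i=F_{i\#}(\vartheta_iN),\qquad
 \|T\|\on E_i=F_{i\#}\bigl(\vartheta_i|\tau_{F_i}|\,\nu\bigr).
\end{equation}
Conversely, every mass-convergent sum of currents $F_{i\#}(\vartheta_iN)$ is a flat chain.
\end{thm}

With $\R^k$ in place of $X$, formula \eqref{eq:main} describes the rectifiable currents with real multiplicity. For $k=1$ there is no branching, $X$ is the product of a line and a Cantor set, and one recovers the decomposition into curve fragments. For $2\le k\le n-2$ infinite branching cannot be avoided, by \cite{Sch16}.

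Our parametrization needs $T$ to be simple. The remaining results hold for all flat chains. For a unit $k$-vector $\xi_0$ let
\[
 \Cone(\xi_0,\varepsilon)=\{t(\xi_0+\zeta):t\ge0,\ |\zeta|\le\varepsilon\}.
\]
A \textbf{cycle} is a current of locally finite mass without boundary. It is \textbf{directed} by a cone if its orientation lies in that cone almost everywhere.

\begin{thm}[Decomposition into directed cycles]\label{thm:cones}
Let $T$ be a flat $k$-chain in $\R^n$ and let $0<\varepsilon<1$. There are unit $k$-vectors $\xi_i$, cycles $S_i$ in $\R^n$ directed by $\Cone(\xi_i,\varepsilon)$, and open boxes $U_i$ such that
\[
 T=\sum_iS_i\on U_i,\qquad \sum_i\M(S_i\on U_i)\le(1+\varepsilon)\M(T).
\]
\end{thm}

Directed cycles are limits of multivalued graphs, and this identifies the measures which carry flat chains. The \textbf{distribution} of a graph over a cube in a finite branched cover is the image of the normalized measure of the part of the cover above that cube. A \textbf{multigraph measure} is a weak* limit of such distributions over a fixed cube in a $k$-plane, where the maps are uniformly bounded and uniformly Lipschitz and the number of sheets is arbitrary.

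\begin{cor}[Measures which carry flat chains]\label{cor:measures}
A finite measure on $\R^n$ is absolutely continuous with respect to the mass of a flat $k$-chain if and only if it is absolutely continuous with respect to a countable sum of $k$-dimensional multigraph measures.
\end{cor}

Finally, we consider flat cochains, that is, $L^\infty$ forms with $L^\infty$ exterior derivative. Such a form is defined only Lebesgue almost everywhere, yet it acts on every flat chain. For a unit $k$-vector $\xi_0$ let $D(z,r,\xi_0)$ be $\xi_0$ times the uniform probability measure on $B(z,r)\cap(z+\spn\xi_0)$. If $\xi_0$ is simple, this is an oriented $k$-disc of mass one.

\begin{thm}[Rademacher theorem for flat cochains]\label{thm:rad}
Let $T=\xi\|T\|$ be a flat $k$-chain and $\Theta$ a flat $k$-cochain in $\R^n$. The limit below exists for $\|T\|$-a.e.~$z$, and for every Borel set $E$
\[
 \Theta(T\on E)=\int_E\ \lim_{r\searrow0}\Theta\bigl(D(z,r,\xi(z))\bigr)\,d\|T\|(z).
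\]
\end{thm}

\subsection{Relation to previous work}
Morgan \cite[Problem~3.8]{Bro} asked whether normal currents are superpositions of integral currents without loss of mass. The answer is positive in dimension one by Smirnov \cite{Smi}, and for cycles of codimension one by the coarea formula \cite[4.5.9]{Fed}. Non-involutive plane fields give counterexamples \cite{Zwo}, but these still decompose into \emph{rectifiable} currents by Alberti's Lusin theorem \cite{Alb91}. This led to the question studied in \cite{Sch16}:
\begin{description}
\item[(Q-MorganRev)] Is every normal $k$-current a superposition of $k$-rectifiable currents?
\end{description}
Schioppa disproved this first in metric spaces \cite{Sch15}, using inverse limits related to those of Cheeger and Kleiner \cite{CK}, and then in $\R^n$ for $2\le k\le n-2$ \cite{Sch16}. Theorem~\ref{thm:main} is a converse to these constructions. For simple currents it shows that branching is the only obstruction to \textbf{(Q-MorganRev)}, even if one keeps the mass constraint. The idea of using inverse limits of branched covers comes from those papers.

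The parallel problem for measures goes back to Alberti, Cs\"ornyei and Preiss \cite{ACP}:
\begin{description}
\item[(Q-Mass)] Which measures carry normal $k$-currents, and which $k$-dimensional objects should replace curves in describing them?
\end{description}
The answer is known for $k=1$ \cite{AM16}, for $k=n-1$ \cite{Alb93,AM23} and for $k=n$. In general neither of the two natural candidates works. Superpositions of $k$-rectifiable measures are too few, by \cite{Sch16}; see \cite[Sec.~4]{AM23}. Measures with $k$ independent Alberti representations are too many, as shown by the recent counterexample to the flat chain conjecture of Alberti, Bellettini, Marchese and Tak\'a\v c \cite{ABMT}; a related example had been announced by M\'ath\'e. Corollary~\ref{cor:measures} answers \textbf{(Q-Mass)} for every $k$.

Two other characterizations of flat chains are available. Alberti and Marchese \cite{AM23} reduce them to normal cycles, and we use their theorem. Bouafia and De Pauw \cite{BDP} describe them by projective tensor products of Lipschitz-free spaces. Neither result gives a parametrization.

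For integral currents of small excess, approximation by multivalued Lipschitz graphs is due to Almgren \cite{Alm}. There the number of sheets is fixed and the constants depend on it, so the result does not pass to diffuse currents. For $k=1$, Theorem~\ref{thm:cones} corresponds to the decomposition of a measure along curves pointing in narrow cones \cite{AM16}. Theorem~\ref{thm:rad} goes back to Wolfe and Whitney for polyhedral chains \cite[Ch.~IX]{Whi}. For differentials of Lipschitz functions it follows from \cite{AM16}. In codimension one there is Anzellotti's representation by cylindrical averages; see \cite{CCDM}.

\subsection{Organization}
The proof has three layers:
\begin{description}
\item[Layer 1] At almost every point, and at \emph{all} small scales, a cycle acts on flat cochains like a family of parallel planes.
\item[Layer 2] A cycle on a torus whose orientation is almost constant in the mean is close in mass to a directed cycle.
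\item[Layer 3] Directed cycles are approximated by graphs over finite covers, and these are nested to form a graph over $X$.
\end{description}

\textbf{Layer 1} (Sec.~\ref{sec:cochains}) contains the main new estimate and proves Theorem~\ref{thm:rad}. A blow-up argument controls only the scales at which $\|T\|$ is doubling, and a stopping time may select exactly the other scales. We use a martingale square function to bound the errors in a large ball by the mass of a \emph{smaller} ball. Rapid growth of the mass then improves the relative error, and this pays for the steep cut-off which the growth requires.

\textbf{Layer 2} (Sec.~\ref{sec:cones}) proves Theorem~\ref{thm:cones}. As in Sullivan's theory of cone structures \cite{Sul}, we separate by Hahn--Banach. We then truncate the resulting closed form where its maximal function is large. Truncations of this kind are standard, see \cite{Schi} for closed forms. Ours also preserves a cone condition, and Layer~1 shows that the truncated region is small for $\|T\|$.

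\textbf{Layer 3} (Sec.~\ref{sec:graphs}) proves Corollary~\ref{cor:measures} and Theorem~\ref{thm:main}. The finite covers come from a Federer--Fleming deformation onto a tilted grid. Related constructions of multigraphs with prescribed tangent planes are due to De Rosa, Lei and Young \cite{DLY}, following Burago and Ivanov \cite{BI}.

\subsection{Notational conventions}
We write $m=n-k$, $z=(x,y)\in\R^k\times\R^m$, $e=e_1\wedge\dots\wedge e_k$ and $dx=dx_1\wedge\dots\wedge dx_k$. The projection $z\mapsto x$ is also called $\pi$. We write $\Lip(f)$ for the Lipschitz constant and $\|\lambda\|_1$ for the total variation norm of a measure. Objects on $\TT^n=\R^n/\Z^n$ are identified with periodic objects on $\R^n$. The letter $C$ denotes constants depending only on $n$, unless stated otherwise.

Multivectors and forms carry the Euclidean norm, which we also use to define mass. For simple currents this is the usual mass. The notation $T=\xi\mu$ always means $\mu=\|T\|$. The space $\spn\xi_0$ is the smallest subspace $V$ with $\xi_0\in\Lambda_kV$. It consists of the vectors $\xi_0\on b$, $b\in\Lambda^{k-1}\R^n$, defined by $p(\xi_0\on b)=\pair{\xi_0}{p\wedge b}$ for covectors $p$.

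Flat chains are the limits in mass of compactly supported normal currents \cite[4.1.17]{Fed}, and they are stable under restriction to Borel sets. We use \cite[Thm.~1.1]{AM23}:
\begin{description}
\item[(Ext)] Every compactly supported flat $k$-chain in $\R^n$, $1\le k<n$, is the restriction of a cycle of finite mass to a Borel set.
\end{description}
Let $\varphi_\rho$ be a standard even mollifier supported in $B(0,\rho)$. Averaging the homotopy formula for translations gives, for normal $W$,
\begin{equation}\label{eq:homotopy}
 W*\varphi_\rho-W=\partial H_\rho W+H_\rho\partial W,\qquad \M(H_\rho W)\le\rho\,\M(W).
\end{equation}
A flat cochain $\Theta$ is a linear functional on compactly supported normal $k$-currents such that $|\Theta(W)|\le|\Theta|\,\M(W)$ and $|\Theta(\partial W')|\le|d\Theta|\,\M(W')$, with finite optimal constants $|\Theta|$ and $|d\Theta|$. It extends to flat chains by continuity. Its \textbf{density along} $T=\xi\mu$ is the function $f$, with $|f|\le|\Theta|$, such that $\Theta(uT)=\int uf\,d\mu$ for bounded Borel $u$ of compact support.

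\section{Flat cochains along a cycle}\label{sec:cochains}

\begin{defn}[Balanced functions]
Let $\mu$ be a Radon measure on $\R^n$, and let $f$ be a Borel map into a Euclidean space with $|f|\le2$. Let $L\ge1$ and $\eta>0$. We say that $f$ is \textbf{$(L,\eta)$-balanced at $(z,r)$ with mean $\bar f$} if $\mu(B(z,r))>0$ and
\begin{equation}\label{eq:balanced}
 \Bigl|\int u\,(f-\bar f)\,d\mu\Bigr|
 \le4tr\,\Lip(u)\,\mu(A)+\eta\Bigl(\frac{\mu(A)\,\mu(B(z,r))}{t}\Bigr)^{1/2}
\end{equation}
for all $t\in(0,1]$ and all Lipschitz $u$ supported in $B(z,Lr)$ with $|u|\le1$. Here $A$ is the closed $tr$-neighbourhood of $\spt u$.
\end{defn}

The point is that $\mu(B(z,r))$ may be much smaller than $\mu(A)$.

\begin{lem}[Balance at all scales]\label{lem:balance}
Let $|f|\le2$.
\begin{enumerate}
\item If $\mu$ and $f$ are $\Z^n$-periodic, then outside a subset of $\TT^n$ of $\mu$-measure at most $C(n,L)\eta^{-2}\int_{\TT^n}|f|^2d\mu$ the following holds: for all $r\le1/(12L)$, $f$ is $(L,\eta)$-balanced at $(z,r)$ with a mean satisfying $|\bar f|\le\eta$.
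\item If $\mu$ is finite, then for $\mu$-a.e.~$z$, for all $L,\eta$ and all sufficiently small $r$, $f$ is $(L,\eta)$-balanced at $(z,r)$ with a mean satisfying $|\bar f-f(z)|\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
\step{Step 1: A summable quantity.}
Consider the $2^n$ grids obtained by translating the dyadic cubes of side $\ell(Q)\le1$ by a vector in $\{0,1/3\}^n$. In case (1), sums and integrals are taken over one period. Let $f_Q$ be the $\mu$-mean of $f$ on $Q$, set to zero if $\mu(Q)=0$. Let $\mathcal D_j(Q)$ be the set of descendants of $Q$ of side $2^{-j}\ell(Q)$, and put
\[
 \alpha(Q)=\sum_{j\ge1}2^{-j}\sum_{P\in\mathcal D_j(Q)}\mu(P)\,|f_P-f_Q|^2 .
\]
Martingale differences are orthogonal. For fixed $j$, each of them is counted at most $j$ times when we sum over the cubes $Q$ of one grid. Hence
\begin{equation}\label{eq:carleson}
 \sum_Q\alpha(Q)\le C\int|f|^2d\mu .
\end{equation}
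Define
\[
 Z_Q=\bigl\{z\in Q:\ \eta^2\mu\bigl(B(z,\ell(Q)/12L)\bigr)\le24\sqrt n\,L\,\alpha(Q)\bigr\}.
\]
Cover $Q$ by $CL^n$ sets of diameter less than $\ell(Q)/12L$. Each of these which meets $Z_Q$ has measure at most $CL\eta^{-2}\alpha(Q)$. So \eqref{eq:carleson} gives
\begin{equation}\label{eq:ZQ}
 \sum_Q\mu(Z_Q)\le CL^{n+1}\eta^{-2}\int|f|^2d\mu .
\end{equation}

\step{Step 2: Proof of the estimate.}
Let $r\le1/(12L)$. On the line, the endpoints of the two grids of mesh $\ell$ are at least $\ell/3$ apart. Hence $B(z,Lr)$ lies in a cube $Q$ of one of the grids with $6Lr<\ell(Q)\le12Lr$. Suppose that $z\notin Z_Q$.

Given $t$, let $j$ be minimal with $\sqrt n\,2^{-j}\ell(Q)\le tr$. Then $j\ge1$ and $2^j\le24\sqrt nL/t$. Each $P\in\mathcal D_j(Q)$ meeting $\spt u$ lies in $A$. Freezing $u$ at a point of $P$ gives
\[
 \Bigl|\int_Pu\,(f-f_Q)\,d\mu\Bigr|\le4tr\,\Lip(u)\mu(P)+\mu(P)|f_P-f_Q| .
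\]
By Cauchy--Schwarz the last terms add up to at most $(2^j\alpha(Q)\mu(A))^{1/2}$. As $z\notin Z_Q$, we obtain \eqref{eq:balanced} with $\bar f=f_Q$.

Part (1) now follows from \eqref{eq:ZQ} and Doob's maximal inequality. Part (2) follows from \eqref{eq:ZQ}, the Borel--Cantelli lemma and martingale convergence, applied to countably many pairs $(L,\eta)$.
\end{proof}

\begin{lem}[Comparison with planes]\label{lem:compare}
For every unit $k$-vector $\xi_0$, every $L\ge1$ and every $\gamma>0$ there is $\eta\in(0,\gamma]$ with the following property. Let $T=\xi\mu$ be a cycle, let $\Theta$ be a flat cochain with $|\Theta|\le1$ and $r|d\Theta|\le\eta$, and let $f$ be its density along $T$. Assume that $\xi$ and $f$ are $(2L,\eta)$-balanced at $(z,r)$ with means $\bar\xi$ and $\bar f$, and that $|\bar\xi-\xi_0|\le\eta$. Then $\bar f$ is within distance $\gamma$ of the convex hull of
\[
 \bigl\{\Theta\bigl(D(z',Lr,\xi_0)\bigr):\ |z'-z|\le2r\bigr\}.
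\]
\end{lem}

\begin{proof}
In this proof $C$ depends on $n$, $\xi_0$ and $L$. It suffices to obtain the distance $C\gamma$ for all small $\gamma\le1/4$, and we take $\eta=\gamma^6$. Normalize so that $z=0$, $r=1$ and $\mu(B(0,1))=1$.

\step{Step 1: Directions of almost invariance.}
Choose $b_1,\dots,b_d$ so that the vectors $\xi_0\on b_i$ form an orthonormal basis of $\spn\xi_0$. Let $V$ be the span of the vectors $\bar\xi\on b_i$. There is a rotation $O$ with $|O-I|\le C\eta$ which maps $\spn\xi_0$ onto $V$. Put $\xi_1=O\xi_0$. For $u\in C^\infty_c(\R^n)$,
\[
 0=T(du\wedge b_i)=\int du(\bar\xi\on b_i)\,d\mu+\int\pair{\xi-\bar\xi}{du\wedge b_i}\,d\mu .
\]
Consequently
\begin{equation}\label{eq:invariance}
 \Bigl|\int\partial_au\,d\mu\Bigr|\le C|a|\max_{1\le l\le n}\Bigl|\int\partial_lu\,(\xi-\bar\xi)\,d\mu\Bigr|\qquad(a\in V).
\end{equation}

\step{Step 2: Choice of a cylinder.}
Write points as $v+v'$ with $v\in V$ and $v'\in V^\perp$, and let $K_s=\{|v|\le Ls,\ |v'|\le s\}$. We argue as in Borel's growth lemma. Set
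\[
 \rho_i=2^{-i-2}\gamma,\qquad s_0=1,\qquad s_{i+1}=s_i+2\rho_i .
\]
Then $s_i<1+\gamma$, so $B(0,1)\subset K_{s_i}\subset B(0,2L)$. As $\mu$ is locally finite, there is a first $i$ with $\mu(K_{s_{i+1}})\le2^9\mu(K_{s_i})$. With $s=s_i$, $\rho=\rho_i$ and $M=\mu(K_s)$ we have
\[
 \mu(K_{s+2\rho})\le2^9M,\qquad M\ge2^{9i}=(\gamma/4\rho)^9 .
\]
Let $u$ be supported in $K_{s+\rho}$, with $|u|\le\rho^{-2}$ and $\Lip(u)\le\rho^{-4}$. Apply \eqref{eq:balanced} to $\rho^2u$ with $t=\rho^5$. This gives
\begin{equation}\label{eq:coarse}
 \Bigl|\int u(f-\bar f)\,d\mu\Bigr|+\Bigl|\int u(\xi-\bar\xi)\,d\mu\Bigr|
 \le CM\bigl(\rho+\eta\rho^{-9/2}M^{-1/2}\bigr)\le C\gamma M .
\end{equation}
Below, $\approx$ means equality up to $C\gamma M$.

\step{Step 3: Mollification.}
Take a smooth product cut-off $G=h(v)g(v')$ with $0\le h,g\le1$, equal to $1$ on $K_s$ and supported in $K_{s+\rho}$, whose factors have $l$-th derivatives bounded by $C\rho^{-l}$ for $l=1,2$. Let $\theta$ be the smooth form defined by $W(\theta)=\Theta(W*\varphi_{\rho^2})$. Then $|\theta|\le1$, $|d\theta|\le\eta$ and $|\nabla^l\theta|\le C\rho^{-2l}$ for $l=1,2$. Since $\M(\partial(GT))\le CM/\rho$, \eqref{eq:homotopy} and \eqref{eq:coarse} give
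\begin{equation}\label{eq:chain}
 \bar f\int G\,d\mu\approx\Theta(GT)\approx\int G\pair{\xi}{\theta}\,d\mu
 \approx\int G\pair{\bar\xi}{\theta}\,d\mu\approx\int G\pair{\xi_1}{\theta}\,d\mu .
\end{equation}

\step{Step 4: Averaging along $V$.}
For $a\in V$ let $u_a=G\pair{\xi_1}{\theta}\,h(v+a)$. This function vanishes unless $|a|\le4L$. Its first and second derivatives are bounded by $C\rho^{-2}$ and $C\rho^{-4}$. By convexity, the translates $u_a(\cdot-ta)$, $0\le t\le1$, are supported in $K_{s+\rho}$. Differentiating in $t$ and using \eqref{eq:invariance} and \eqref{eq:coarse}, we get
\[
 \int u_a\,d\mu\approx\int u_a(\cdot-a)\,d\mu .
\]
Integrate over $a\in V$ and divide by $\int_Vh$. The result is
\begin{equation}\label{eq:average}
 \int G\pair{\xi_1}{\theta}\,d\mu\approx\int G\,\psi(v')\,d\mu,\qquad
 \psi(v')=\frac{\int_Vh(v)\pair{\xi_1}{\theta(v+v')}\,dv}{\int_Vh}.
\end{equation}
As $\int G\,d\mu\ge M$, \eqref{eq:chain} and \eqref{eq:average} show that $\bar f$ is within $C\gamma$ of an average of values $\psi(v')$ with $|v'|\le1+\gamma$.

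Replacing $h$ by the indicator of $\{|v|\le L\}$ changes $\psi(v')$ by at most $C\gamma$ and yields $D(v',L,\xi_1)(\theta)$. The current $D(v',L,\xi_1)$ has mass $1$ and boundary mass at most $n/L$. By the homotopy formula, rotating it to $D(v',L,\xi_0)$ changes the value by at most $C\eta$. Finally, $D(v',L,\xi_0)(\theta)$ is an average of the values $\Theta(D(z',L,\xi_0))$ over $|z'-v'|\le\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rad}]
By restriction to large balls and \textbf{(Ext)}, we may assume that $T$ is a cycle of finite mass. We may also assume $|\Theta|\le1$. Let $f$ be the density of $\Theta$ along $T$, and let $z$ satisfy Lemma~\ref{lem:balance}(2) for both $\xi$ and $f$. Put $\xi_0=\xi(z)$ and fix $L$ and $\gamma$. For $|z'-z|\le2r$ the homotopy formula gives
\[
 \bigl|\Theta(D(z',Lr,\xi_0))-\Theta(D(z,Lr,\xi_0))\bigr|\le2r|d\Theta|+2n/L .
\]
Lemma~\ref{lem:compare} applies for all small $r$, so
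\[
 \limsup_{r\searrow0}\bigl|\Theta(D(z,r,\xi_0))-f(z)\bigr|\le2\gamma+2n/L .
\]
Let $\gamma\searrow0$ and $L\nearrow\infty$.
\end{proof}

\section{Cycles directed by a cone}\label{sec:cones}

Note that a $k$-covector $\omega$ is nonnegative on $\Cone(\xi_0,\varepsilon)$ exactly when $\varepsilon|\omega|\le\pair{\xi_0}{\omega}$. The next lemma says that if a bounded closed form of this kind is small along $T$, then at most points of $T$ all its small-scale \emph{Lebesgue} averages are small.

\begin{lem}[A maximal estimate]\label{lem:max}
Given a unit $k$-vector $\xi_0$, $K\ge1$ and $\varepsilon>0$, there are $\delta_1,r_0>0$ with the following property. Let $T=\xi\mu$ be a cycle on $\TT^n$, and let $\theta$ be a smooth closed form on $\TT^n$ such that
\[
 |\theta|\le1,\qquad|\theta|\le K\pair{\xi_0}{\theta},\qquad
 \int_{\TT^n}\bigl(|\xi-\xi_0|+|\theta|\bigr)\,d\mu\le\delta_1 .
\]
Let $U$ be the set of $z$ such that the Lebesgue average of $|\theta|$ on $B(z,r)$ is at least $1/K$ for some $r\le r_0$. Then $\mu(U)\le\varepsilon$.
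\end{lem}

\begin{proof}
Let $V=\spn\xi_0$ and $L=1+3K$. Consider such a ball and rescale it to $B(0,1)$. By Fubini's theorem there is $z_0$ with $|z_0|\le1$ and
\[
 \int_{V\cap B(0,1)}\pair{\xi_0}{\theta(z_0+v)}\,dv\ge(CK^2)^{-1}.
\]
Given $|z'|\le2$, put $b=z'-z_0$, so that $|b|\le3$, and define
\[
 I(s)=\int_{V\cap B(0,1+3Ks)}\pair{\xi_0}{\theta(z_0+sb+v)}\,dv\qquad(0\le s\le1).
\]
As $\theta$ is closed, $\partial_b\theta=d(\iota_b\theta)$. As $\xi_0\in\Lambda_kV$, the divergence theorem in $V$ gives
\[
 I'(s)=\int_{V\cap\partial B(0,1+3Ks)}\bigl(3K\pair{\xi_0}{\theta}+\pair{\xi_0}{p\wedge\iota_b\theta}\bigr)\ge0,
\]
where $p$ is the outer unit conormal. Hence $I(1)\ge I(0)$. Returning to the original scale, we find $\gamma=\gamma(n,K)>0$ such that
\[
 D(z',Lr,\xi_0)(\theta)\ge3\gamma\qquad\text{whenever }|z'-z|\le2r .
\]
Take $\eta\le\gamma$ from Lemma~\ref{lem:compare}. By that lemma, the functions $\xi-\xi_0$ and $\pair{\xi}{\theta}$ cannot both be $(2L,\eta)$-balanced at $(z,r)$ with means of norm at most $\eta$. With $r_0=1/(24L)$, Lemma~\ref{lem:balance}(1) gives $\mu(U)\le C(n,L)\eta^{-2}\delta_1$.
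\end{proof}

\begin{thm}[Approximation by directed cycles]\label{thm:torus}
For every unit $k$-vector $\xi_0$ and every $\varepsilon\in(0,1/2]$ there is $\delta>0$ with the following property. If $T=\xi\mu$ is a cycle on $\TT^n$ with $\int|\xi-\xi_0|\,d\mu\le\delta\,\M(T)$, then there is a cycle $S$ on $\TT^n$, directed by $\Cone(\xi_0,\varepsilon)$, with $\M(T-S)\le\varepsilon\,\M(T)$.
\end{thm}

\begin{proof}
Write $\Cone=\Cone(\xi_0,\varepsilon)$. Assume $\M(T)=1$ and $\delta\le\varepsilon/16$, and suppose that no such $S$ exists.

\step{Step 1: Separation.}
Let $\mathcal A$ be the set of $\Cone$-valued measures within mass distance $\varepsilon$ of $T$. It is nonempty, convex and weak* compact, and it misses the weak* closed subspace of cycles. So there is a continuous form $\omega_0$ which vanishes on cycles and has a positive lower bound on $\mathcal A$. After mollification we may take $\omega_0$ smooth. Since it vanishes on cycles, it is closed and has Lebesgue mean zero.

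If $\omega_0$ were everywhere nonnegative on $\Cone$, integrating $\varepsilon|\omega_0|\le\pair{\xi_0}{\omega_0}$ would give $\omega_0=0$. So we may normalize the minimum of $\pair{\zeta}{\omega_0(z)}$, over $z\in\TT^n$ and unit $\zeta\in\Cone$, to be $-1$.

Let $U$ be a Borel set with $\mu(U)\le\varepsilon/16$. Add to $\xi_0\mu\on U^c$ an atom of mass $\varepsilon/2$ whose position and direction realize this minimum. The sum belongs to $\mathcal A$, so $\int_{U^c}\pair{\xi_0}{\omega_0}\,d\mu>\varepsilon/2$.

Let $\xi_0^\flat$ be the constant form dual to $\xi_0$, and put $\omega=\omega_0+3\xi_0^\flat$ and $w=\pair{\xi_0}{\omega}$. Since $\xi_0^\flat\ge1/3$ on unit vectors of $\Cone$, the form $\omega$ is nonnegative on $\Cone$. We have obtained
\begin{gather}
 d\omega=0,\qquad\varepsilon|\omega|\le w,\qquad\int_{\TT^n}w\,dz=3,\qquad T(\omega)\le3,\label{eq:omega}\\
 \int_{U^c}w\,d\mu>3+\varepsilon/4\qquad\text{whenever }\mu(U)\le\varepsilon/16.\label{eq:large}
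\end{gather}

\step{Step 2: Truncation of $\omega$.}
Let $\Lambda$ be large. Call an open ball of $\R^n$ \emph{heavy} if the Lebesgue average of $w$ on it is at least $\Lambda$. By \eqref{eq:omega}, heavy balls have radius at most $C\Lambda^{-1/n}$. Let $U$ be their union and put
\[
 R(z)=\sup\bigl\{(r-|z-z'|)_+:\ B(z',r)\text{ heavy}\bigr\},
\]
with $\sup\emptyset=0$. The function $R$ is periodic and $1$-Lipschitz, and $U=\{R>0\}$.

Let $\tau>0$; it will be chosen last, depending on $\omega$. The smooth function $R_\tau=R*\varphi_\tau+2\tau$ is $1$-Lipschitz and lies between $R+\tau$ and $R+3\tau$. Put $\beta=\varepsilon/2\le1/4$. For $|b|\le1$ the map $\psi_b(z)=z+\beta R_\tau(z)b$ is a diffeomorphism of $\TT^n$ homotopic to the identity. Let $\tilde\omega$ be the average of $\psi_b^*\omega$ over the unit ball of parameters $b$, and let $\tilde w=\pair{\xi_0}{\tilde\omega}$. Then $\tilde\omega$ is smooth and closed, and $T(\tilde\omega)=T(\omega)$.

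Since $D\psi_b-I$ has rank at most one,
\begin{equation}\label{eq:pullback}
 \psi_b^*\omega(z)=\omega(\psi_b(z))+\beta\,dR_\tau(z)\wedge\iota_b\,\omega(\psi_b(z)).
\end{equation}
The last term has norm at most $w(\psi_b(z))/2$. Let $\bar w(z)$ be the average of $w$ on $B(z,\beta R_\tau(z))$. The ball $B(z,R_\tau(z))$ is not heavy, because $R_\tau>R$. Therefore
\begin{equation}\label{eq:tilde}
 \tilde w\ge\bar w/2,\qquad|\tilde\omega|\le2\bar w/\varepsilon\le K_0\Lambda,\qquad K_0=2\beta^{-n}/\varepsilon .
\end{equation}
In particular
\begin{equation}\label{eq:upper}
 \int\tilde w\,d\mu=T(\tilde\omega)+\int\pair{\xi_0-\xi}{\tilde\omega}\,d\mu\le3+K_0\Lambda\delta .
\end{equation}
On $U^c$ we have $R_\tau\le3\tau$, and $\iota_b\,\omega(z)$ has average zero in $b$. So by \eqref{eq:pullback}, for small $\tau$,
\begin{equation}\label{eq:offU}
 \tilde w\ge w-\varepsilon/8\qquad\text{on }U^c .
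\end{equation}

\step{Step 3: The truncated form is large near $U$.}
Let $z\in U$. Choose a heavy ball containing $z$ with radius $r\ge R(z)/2$, and put $r_1=\max(2r,\tau)$. The average of $w$ on $B(z,r_1)$ is at least $2^{-n}\Lambda$. If $r_1=2r$ this follows by inclusion. If $r_1=\tau$ it holds because the ball contains a point where $w\ge\Lambda$, and for small $\tau$ the oscillation of $w$ on it is at most $1$.

As $R_\tau(z)\le4r_1$ and $\beta\le1/4$, we have $\psi_b^{-1}(B(z,r_1))\subset B(z,3r_1)$. The Jacobian of $\psi_b$ is at most $2$. Hence
\[
 \int_{B(z,3r_1)}\tilde w\ge\frac12\int_{B(z,3r_1)}\bar w\ge\frac14\int_{B(z,r_1)}w ,
\]
and the average of $|\tilde\omega|$ on $B(z,3r_1)$ is at least $\Lambda/C$.

\step{Step 4: Choice of the constants.}
Let $\theta=\tilde\omega/(K_0\Lambda)$. By \eqref{eq:tilde} and Step~3 there is $K=K(n,\varepsilon)$, independent of $\Lambda$, such that $|\theta|\le1$, $|\theta|\le K\pair{\xi_0}{\theta}$, and each $z\in U$ is the centre of a ball of radius at most $C\Lambda^{-1/n}+3\tau$ on which $|\theta|$ has average at least $1/K$. By \eqref{eq:upper},
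\[
 \int|\theta|\,d\mu\le K(3/\Lambda+\delta).
\]
Take $\delta_1$ and $r_0$ from Lemma~\ref{lem:max} for $\xi_0$, $K$ and $\varepsilon/16$. Choose first $\Lambda$ large, then $\delta$ small, and finally $\tau$ small, so that the lemma applies, the above radii are at most $r_0$, and $K_0\Lambda\delta\le\varepsilon/8$. Only $\tau$ depends on $T$. We obtain $\mu(U)\le\varepsilon/16$. But $\tilde w\ge0$, so \eqref{eq:upper} and \eqref{eq:offU} give $\int_{U^c}w\,d\mu\le3+\varepsilon/4$. This contradicts \eqref{eq:large}.
\end{proof}

For every positive measure $\lambda$ one has $\int|\xi-\xi_0|\,d\mu\le2\,\M(T-\xi_0\lambda)$. So the hypothesis of Theorem~\ref{thm:torus} only asks that $T$ be relatively close in mass to some $\xi_0\lambda$. In this form the theorem transfers, by a linear change of variables, to any flat torus, with $\delta$ depending also on the torus.

We now localize. For a box $B$ we write $\lambda B$ for its dilate about its centre.

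\begin{lem}[Good boxes]\label{lem:boxes}
Let $T=\xi\mu$ be a flat $k$-chain. For $\mu$-a.e.~$z$ the following holds. Let $d=\dim\spn\xi(z)$, let $\Phi$ be a linear automorphism of $\R^n$ mapping $\R^d\times\{0\}$ onto $\spn\xi(z)$, and let $\kappa,\varepsilon\in(0,1/2)$. Then there are arbitrarily small $r$ such that
\[
 B=z+r\Phi\bigl([-\tfrac12,\tfrac12]^d\times[-\tfrac14,\tfrac14]^{n-d}\bigr),\qquad
 \hat B=z+r\Phi\bigl([-\tfrac12,\tfrac12)^n\bigr)
\]
satisfy $\mu(B)>0$, $\mu(\partial B)=0$ and, with $C$ depending only on $n$:
\begin{description}
\item[(Box1)] $\mu(\lambda B)\le C\lambda^{n+1}\mu(B)$ for all $\lambda\ge1$.
\item[(Box2)] $\mu\bigl(B\setminus\Int((1-\kappa)B)\bigr)\le C\kappa\,\mu(B)$.
\item[(Box3)] There is an $r\Phi\Z^n$-periodic cycle $S$, directed by $\Cone(\xi(z),\varepsilon)$, with $\M(T\on B-S\on\hat B)\le\varepsilon\mu(B)$.
\end{description}
\end{lem}

\begin{proof}
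\step{Step 1: Blow-up.}
The statement is local, so by \textbf{(Ext)} we may assume $T=T'\on E$ for a cycle $T'$. Let $z$ be a $\mu$-Lebesgue point of $\xi$ and a $\|T'\|$-density point of $E$, with $\liminf_{r\searrow0}r^{-n}\mu(B(z,r))>0$. Almost every $z$ has these properties. Put $\xi_0=\xi(z)$, and let $B_1$ be the box in the statement with centre $0$ and $r=1$.

The function $r\mapsto r^{-n-1}\mu(z+rB_1)$ tends to infinity as $r\searrow0$ and is bounded on each $[1/i,\infty)$. Choose $r_i\ge1/i$ at which it is at least half of its supremum on that interval. Then $r_i\to0$ and
\begin{equation}\label{eq:doubling}
 \mu(z+\lambda r_iB_1)\le2\lambda^{n+1}\mu(z+r_iB_1)\qquad(\lambda\ge1).
\end{equation}
Let $\mu_i$, $T_i$ and $T_i'$ be the blow-ups of $\mu$, $T$ and $T'$ at scale $r_i$, viewed as measures and divided by $\mu(z+r_iB_1)$. On bounded sets, $T_i-\xi_0\mu_i$ and $T_i'-\xi_0\mu_i$ tend to zero in mass. Along a subsequence $\mu_i$ converges weak* to a measure $\mu_\infty$, and $\xi_0\mu_\infty$ is a cycle. Testing with the forms $du\wedge b$ shows that $\mu_\infty$ is invariant under translations along $\spn\xi_0$.

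A given point lies in the shell $sB_1\setminus\Int((1-\kappa)sB_1)$ for a set of $s\in[1,2]$ of length at most $2\kappa$. So we can choose $s\in[1,2]$ such that this shell has $\mu_\infty$-measure at most $C\kappa$, and $\partial(sB_1)$ is null for $\mu_\infty$ and for all $\mu_i$. With $r=sr_i$ and $i$ large, this choice and \eqref{eq:doubling} give \textbf{(Box1)} and \textbf{(Box2)}.

\step{Step 2: Closing up on a torus.}
We work on the torus $\R^n/s\Phi\Z^n$. The box $sB_1$ spans a full period along $\spn\xi_0$, so $Z_\infty=\xi_0\mu_\infty\on sB_1$ is a cycle on this torus. Given $\delta>0$, take $G\in C_c^\infty(\Int sB_1)$ with $0\le G\le1$ and $\int_{sB_1}(1-G)\,d\mu_\infty<\delta$. Let $W_i=GT_i'$. The masses $\M(\partial W_i)$ are bounded, so we can fix $\rho$ with $\rho\,\M(\partial W_i)\le\delta$ for all $i$. By \eqref{eq:homotopy},
\[
 Z_i=W_i+H_\rho\partial W_i+(Z_\infty-W_i)*\varphi_\rho
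\]
is a cycle on the torus. As $W_i*\varphi_\rho\to(GZ_\infty)*\varphi_\rho$ in mass,
\[
 \limsup_{i\to\infty}\M(Z_i-\xi_0\mu_i\on sB_1)\le3\delta .
\]
Also $\mu_i(sB_1)\ge1$. For $\delta$ small and $i$ large, apply Theorem~\ref{thm:torus} to $Z_i$ with $\varepsilon/2$ in place of $\varepsilon$. Scaling back gives \textbf{(Box3)}.
\end{proof}

If $\Phi$ and $\Phi^{-1}$ range over a bounded set, \textbf{(Box1)} bounds the measure of any fixed enlargement of the circumscribed ball by a multiple of $\mu(B)$. The usual proof of Vitali's covering theorem then gives:
\begin{description}
\item[(Vit)] Every open set is covered, up to a $\mu$-null set, by countably many disjoint boxes of this kind which it contains, with diameters below any given bound.
\end{description}
The parameter $\varepsilon$ may depend on the centre of the box.

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
Apply \textbf{(Vit)} with $\Phi$ orthogonal and with $\varepsilon'=\varepsilon/3$ in \textbf{(Box3)}. We obtain disjoint open boxes $U_l$ and directed cycles $S_l$ with
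\[
 \M\Bigl(T-\sum_lS_l\on U_l\Bigr)\le\varepsilon'\M(T),\qquad
 \sum_l\M(S_l\on U_l)\le(1+\varepsilon')\M(T).
\]
The remainder is again a flat chain, so we can iterate. The masses of all the pieces add up to at most $\frac{1+\varepsilon'}{1-\varepsilon'}\M(T)\le(1+\varepsilon)\M(T)$.
\end{proof}

\section{Graphs over the branched solenoid}\label{sec:graphs}

\begin{constr}[The branched solenoid]\label{constr:X}
\step{Step 1: Finite covers.}
Finitely many rational affine hyperplanes cut $\R^k$ into closed convex chambers. Take $q$ copies of each chamber, and call them cells. Whenever two chambers share a $(k-1)$-face, choose a bijection between their copies and glue corresponding cells along that face. We call the result $\pi:Y\to\R^k$ a \textbf{finite branched cover}. It can branch only over faces of codimension at least two. Each cell receives the orientation of $\R^k$ and $1/q$ times Lebesgue measure.

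A map on $Y$, or on the part of $Y$ above a cube, is \textbf{$L$-Lipschitz} if it is $L$-Lipschitz on each cell. Because cells are glued in pairs, the average of such a map over the $q$ sheets is $L$-Lipschitz on the base. For the same reason, the interior faces cancel in Stokes' formula.

\step{Step 2: The inverse limit.}
There are countably many finite branched covers. List them as $Y_1,Y_2,\dots$, each occurring infinitely often, and let $q_i$ be the number of sheets of $Y_i$. Let $X_l$ be the fibre product of $Y_1,\dots,Y_l$: take all their hyperplanes, label the sheets by $l$-tuples, and glue coordinate by coordinate. We define $X=\varprojlim X_l$. Away from the rational hyperplanes,
\[
 X=\R^k\times\prod_i\{1,\dots,q_i\},
\]
and $\nu$ is the product of Lebesgue measure and the uniform probability measures. Thus the sheet labels in different $Y_i$ are independent. The symbol $N$ stands for $\nu$ with the orientation $e$.

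A map $f$ on $X$ is \textbf{Lipschitz} if it is a uniform limit of maps $f_j$, each Lipschitz on some $X_l$, with $\Lip(f_i-f_j)\to0$ as $i,j\to\infty$. We set $Df=\lim Df_j$ in $L^\infty(\nu)$ and $\Lip(f)=\lim\Lip(f_j)$. Integration by parts on the $X_l$ shows that $Df$ does not depend on the sequence.
\end{constr}

For a cube $W\subset\R^m$ of side $r/2$, let $\phi_W:\R^m/r\Z^m\to W$ be the map which folds by reflections in the faces of $W$. It is $1$-Lipschitz and is the identity on $W$. In this section cubes are parallel to the axes. For $S=\zeta\|S\|$ we write $S\on dx=\pair{\zeta}{dx}\|S\|$.

\begin{lem}[Directed cycles are limits of graphs]\label{lem:stepped}
Let $\xi_0$ be a unit $k$-vector with $\pair{\xi_0}{dx}>0$. There are $\varepsilon_0,L>0$ such that $dx$ is positive on $\Cone(\xi_0,\varepsilon_0)\setminus\{0\}$ and the following holds. Let $S\ne0$ be an $r\Z^n$-periodic cycle directed by this cone. Let $P\subset\R^k$ and $W\subset\R^m$ be closed cubes of sides $r$ and $r/2$, and view $S\on dx$ as a measure on $P\times(\R^m/r\Z^m)$. Then its normalized image under $\mathrm{id}\times\phi_W$ is a weak* limit of distributions of graphs of $L$-Lipschitz maps $\pi^{-1}(P)\to W$ on finite branched covers. If $\xi_0=e$, then $L>0$ can be prescribed arbitrarily.
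\end{lem}

\begin{proof}
We first take $r=1$ and $P=[-\frac12,\frac12]^k$.

\step{Step 1: A tilted grid.}
Take an orthonormal basis $u_1,\dots,u_n$ such that $dx$ vanishes on none of its coordinate $k$-vectors $u_I$. Choose the sign of each $u_I$ so that $\pair{u_I}{dx}>0$. Then $e=\sum_I\pair{u_I}{dx}u_I$ lies in the interior of the cone generated by the $u_I$.

Let $\Delta_t(x,y)=(x,ty)$. As $t\to\infty$, $\Delta_t^{-1}\xi_0$ tends to a positive multiple of $e$. So for large $t$ the $k$-vector $\xi_0$ is interior to the cone generated by the $\Delta_tu_I$. If $\xi_0=e$ this is true for all $t>0$, and the slopes of these planes over $\R^k$ tend to zero with $t$. Replace the basis by a rational basis close to $(\Delta_tu_i)$. Let $L$ bound the slopes of its coordinate $k$-planes, and choose $\varepsilon_0$ so that their cone contains $\Cone(\xi_0,\varepsilon_0)$.

\step{Step 2: Discretization.}
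After mollifying $S$ and adding a small constant multiple of $\xi_0$, we may assume that $S$ has density $\sum_Is_Iu_I$ in the coordinates of the new basis, with smooth $s_I>0$. Take a grid of small mesh in these coordinates which is invariant under $\Z^n$. Give each $k$-face of direction $I$ a weight equal to the integral of $s_I$ over the dual $(n-k)$-face.

The boundary of this chain at a $(k-1)$-face is, by the divergence theorem, the integral of a component of $\partial S$ over the dual cell. It therefore vanishes. We obtain polyhedral cycles on $\TT^n$ with positive weights, and they converge weak* to $S$ as the mesh tends to zero. Being a cycle is a finite system of linear equations with integer coefficients, so we may perturb the weights to be rational. Thus $S$ is a weak* limit of positive multiples of integral cycles $\Sigma$ with positive weights.

\step{Step 3: The cover.}
Lift $\Sigma$ to $\R^k\times\TT^m$. Each face is the graph of an affine map of slope at most $L$ over a rational parallelepiped. Take the hyperplanes bounding $[-1,1]^k$ and those bounding the parallelepipeds which meet this cube. Over each chamber in the cube, $\Sigma$ is given by a finite list of affine maps into $\TT^m$, repeated according to multiplicity.

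Since $\partial\Sigma=0$, the lists of two adjacent chambers have the same restrictions to their common face. So all lists have the same length $q$, and we can match them across each face. Extend the gluing arbitrarily outside the cube. We obtain a cover $Y$ and an $L$-Lipschitz map $f:\pi^{-1}((-1,1)^k)\to\TT^m$ whose graph is $\Sigma$. Its distribution over $P$ is $q^{-1}\Sigma\on dx$. All the measures involved have uniform $x$-marginal, so no mass accumulates over $\partial P$. The maps $\phi_W\circ f$ are as required.

For general $r$ and $P$ we transplant these maps by homotheties. On the base we use rational homotheties converging to the correct one, so that the covers remain rational. This is possible because $f$ is defined over a neighbourhood of $P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measures}]
Let $T\ne0$ be a flat chain, and take a point $z$ as in Lemma~\ref{lem:boxes}. Choose orthonormal coordinates with $\spn\xi(z)=\R^d\times\{0\}$ and $\pair{\xi(z)}{dx}>0$. For $\Phi=I$ and small $\varepsilon$, \textbf{(Box3)} gives a cycle $S$ to which Lemma~\ref{lem:stepped} applies, and $S\on dx$ is not singular to $\|T\|$ on some set $P\times W$. Folding fixes $P\times W$. So $\|T\|$ is not singular to some multigraph measure. Applying this to the restrictions of $T$, an exhaustion argument shows that $\|T\|$ is absolutely continuous with respect to a countable sum of multigraph measures.

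Conversely, consider the graphs defining a multigraph measure $\lambda$, with weight $1/q$ on each of their $q$ sheets. As currents they have uniformly bounded supports, masses and boundary masses. A subsequence converges to a normal current $G$ such that, in suitable coordinates, $G\on dx$ is a positive multiple of $\lambda$. Hence $\lambda\ll\|G\|$. For countably many $\lambda$, restrict these currents to suitable disjoint Borel sets and add them with small positive weights.
\end{proof}

For a linear map $A:\R^k\to\R^m$ let $\tau(A)=(e_1+Ae_1)\wedge\dots\wedge(e_k+Ae_k)$. We now consider flat chains of the form
\begin{equation}\label{eq:setup}
 T=\tau(A(z))\,\sigma,\qquad|\tau(A(z))|\le2,
\end{equation}
where $\sigma$ is a finite positive measure on a compact set $K$ and $A$ is continuous on $K$. Thus $\sigma=T\on dx$ and $\sigma\le\|T\|\le2\sigma$.

\begin{lem}[Thin boxes]\label{lem:thin}
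Let $T$ be as in \eqref{eq:setup} and let $a,\kappa\in(0,1/2)$. Every open set is covered, up to a $\sigma$-null set, by disjoint boxes $B=\{|\cdot|_B\le1\}$ which it contains, of arbitrarily small diameter and positive measure, where
\[
 |(x,y)|_B=\max\Bigl(\frac{|x-x_B|_\infty}{r_B},\ \frac{|y-y_B-A_B(x-x_B)|_\infty}{a\,r_B}\Bigr),
\]
$(x_B,y_B)\in K$ and $A_B=A(x_B,y_B)$. With $P_B=\pi(B)$, $B^\circ=\{|\cdot|_B<1-\kappa\}$ and $\sigma_B=\sigma\on B/\sigma(B)$, these boxes satisfy:
\begin{description}
\item[(Core)] $\sigma_B(B^\circ)\ge1-C\kappa$.
\item[(Graph)] There is a probability measure $\lambda_B$ with $\|\lambda_B-\sigma_B\|_1\le\kappa$ which is a weak* limit of distributions of graphs $(\pi,f):\pi^{-1}(P_B)\to B$ on finite branched covers, with $\Lip(f-A_B\pi)\le a$.
\end{description}
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:boxes} and \textbf{(Vit)} with $\Phi(x,y)=(x,A(z)x+2ay)$. The boxes have the stated form with $r_B=r/2$, and \textbf{(Box2)} gives \textbf{(Core)}. The affine map
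\[
 (x,y)\mapsto\bigl(x,\ y_B+A_B(x-x_B)+2ay\bigr)
\]
preserves $x$ and sends $P_B\times W$ to $B$, where $W=[-r/4,r/4]^m$. If $\varepsilon$ is small, its inverse takes the cycle of \textbf{(Box3)} to an $r\Z^n$-periodic cycle directed by a narrow cone about $e$. Apply Lemma~\ref{lem:stepped} with $L=1/2$ and map back. Folding fixes $B$, so \textbf{(Box3)} gives $\|\lambda_B-\sigma_B\|_1\le C\varepsilon\le\kappa$.
\end{proof}

We call these sets \textbf{$(a,\kappa)$-boxes}. It matters below that the constant in \textbf{(Core)} does not depend on $a$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\step{Step 1: Reduction to one piece.}
It suffices to show that every nonzero simple flat chain $T$ has one Borel set $E$ of positive measure for which \eqref{eq:main} holds. Indeed, a maximal disjoint family of such sets is countable. It covers almost everything, as otherwise we could apply the claim to the restriction of $T$ to the complement.

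After an orthogonal change of coordinates and a restriction given by Lusin's theorem, we may assume \eqref{eq:setup}, with $\sigma\ne0$ and $|A|\le\varepsilon/2$.

\step{Step 2: A tree of boxes.}
For $j\ge0$ put $\kappa_j=c\,2^{-j}$ and $a_j=c'4^{-j}$. The constant $c=c(n)$ will be fixed in Step~5, and $c'$ is then chosen small in terms of $c$ and $\varepsilon$.

Generation $0$ consists of a single $(a_0,\kappa_0)$-box $B_0$. Given a box $B$ of generation $j$, Lemma~\ref{lem:thin} provides finitely many disjoint $(a_{j+1},\kappa_{j+1})$-boxes $B'\subset B$, its \emph{children}, with
\begin{equation}\label{eq:children}
 \sum_{B'}\sigma_B(B')\ge1-C\kappa_j .
\end{equation}
We take all boxes $B$ of generation $j$ so small that
\begin{equation}\label{eq:small}
 \diam B\le2^{-j},\qquad|A-A_B|\le a_j\quad\text{on }K\cap B .
\end{equation}

\step{Step 3: One finite graph in each box.}
Let $\ell_B$ be the uniform probability measure on $P_B$. For $B$ of generation $j$ we select a graph $F_B=(\pi,f_B)$ from the sequence in \textbf{(Graph)}. For a child $B'$, let $q_{B'}(x)$ be the fraction of the sheets over $x$ which $F_B$ maps into $B'^\circ$. We claim that, far enough along the sequence,
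\begin{equation}\label{eq:transition}
 \sum_{B'}\bigl\|q_{B'}\ell_B-\sigma_B(B')\,\ell_{B'}\bigr\|_1\le C\kappa_j .
\end{equation}
By \textbf{(Core)} there are Lipschitz functions $0\le v_{B'}\le1_{B'^\circ}$ with $\int v_{B'}\,d\sigma_{B'}\ge1-C\kappa_j$. Since $\pi_\#\lambda_{B'}=\ell_{B'}$, property \textbf{(Graph)} for $B$ and for its children gives
\[
 \sum_{B'}\bigl\|\pi_\#(v_{B'}\lambda_B)-\sigma_B(B')\,\ell_{B'}\bigr\|_1\le C\kappa_j .
\]
Let $\tilde q_{B'}$ be the average of $v_{B'}\circ F_B$ over the sheets. Along the sequence these functions are uniformly Lipschitz, and $\tilde q_{B'}\ell_B$ converges weak* to $\pi_\#(v_{B'}\lambda_B)$. The convergence therefore holds in total variation. This gives \eqref{eq:transition} with $\tilde q_{B'}$ in place of $q_{B'}$. By \eqref{eq:children} we then have $\sum\int\tilde q_{B'}\,d\ell_B\ge1-C\kappa_j$. As $\tilde q_{B'}\le q_{B'}$ and $\sum q_{B'}\le1$, the claim follows.

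We realize the cover of $f_B$ as some $Y_{i(B)}$, with distinct indices $i(B)$ for distinct boxes. Thus $f_B$ is a function on $\pi^{-1}(P_B)\subset X$.

\step{Step 4: Nesting the graphs.}
Write $B^-$ for the parent of $B$. Give $B_0$ a formal parent $*$, with
\[
 f_*=y_{B_0}+A_{B_0}(\pi-x_{B_0}),\qquad F_*=(\pi,f_*),\qquad t_*=2 .
\]
For $B$ of generation $j$ define recursively
\[
 t_B=\min\Bigl(2,\ \frac{2}{\kappa_j}\bigl(1-|F_{B^-}|_B\bigr)_+,\ 2\,(t_{B^-}-1)_+\Bigr).
\]
This function vanishes over $\partial P_B$, and we extend it by zero outside $\pi^{-1}(P_B)$. Where $t_B>0$ we have $F_{B^-}\in B$ and $t_{B^-}>1$. By induction, the sets $\{t_B>0\}$ of one generation are disjoint.

By \textbf{(Graph)} and \eqref{eq:small},
\[
 \Lip(f_{B^-}-A_B\pi)\le8a_j .
\]
So $|F_{B^-}|_B$ is $8/r_B$-Lipschitz. The quantity $\kappa_jr_B$ decreases at least by a factor $2$ from parent to child, and induction gives $\Lip(t_B)\le16/(\kappa_jr_B)$. Put
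\[
 g_j=\sum_{B\text{ of generation }j}\min(t_B,1)\,(f_B-f_{B^-}).
\]
This function is defined on some $X_l$. Where $t_B>0$, both $F_B$ and $F_{B^-}$ lie in $B$, so $|f_B-f_{B^-}|\le Ca_jr_B$. Also $\Lip(f_B-f_{B^-})\le9a_j$. Hence
\[
 \|g_j\|_\infty\le C2^{-j},\qquad\Lip(g_j)\le Ca_j/\kappa_j=C(c'/c)2^{-j}.
\]
For $c'$ small, $f=f_*+\sum_jg_j$ is therefore $\varepsilon$-Lipschitz on $X$. Let $F=(\pi,f)$. If $t_B>1$, the same is true for all ancestors of $B$, and the sum telescopes:
\begin{equation}\label{eq:telescope}
 f_*+g_0+\dots+g_j=f_B\qquad\text{on the open set }\{t_B>1\}.
\end{equation}

\step{Step 5: The points which survive all generations.}
Let $\Omega_*=X$ and $\Omega_B=\Omega_{B^-}\cap\{F_{B^-}\in B^\circ\}$. By induction $t_B=2$ on $\Omega_B$. Let $V_0$ be the volume of $P_{B_0}$, and set
\[
 p_B=V_0^{-1}\pi_\#(\nu\on\Omega_B),\qquad
 d_j=\sum_{B\text{ of generation }j}\bigl\|p_B-\sigma_{B_0}(B)\,\ell_B\bigr\|_1 .
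\]
Clearly $d_0\le C\kappa_0$. The set $\Omega_B$ is determined by $x$ and by the sheet labels of the strict ancestors of $B$. These labels are independent of the label in $Y_{i(B)}$, so $p_{B'}=q_{B'}p_B$ for each child $B'$. From $\sum q_{B'}\le1$ and \eqref{eq:transition} we get
\[
 d_{j+1}\le d_j+C\kappa_j .
\]
Fix $c$ so that $d_j\le1/4$ for all $j$. The decreasing intersection
\[
 \Omega=\bigcap_j\ \bigcup_{B\text{ of generation }j}\Omega_B
\]
then satisfies $\nu(\Omega)\ge\frac34V_0$.

A point $p\in\Omega$ determines a nested sequence of boxes $B_j$ with $p\in\Omega_{B_j}$. By \eqref{eq:telescope}, $F(p)=\lim F_{B_j}(p)$. This is the common point of the $B_j$, and it lies in $K$. For almost every such $p$, \textbf{(Graph)} and \eqref{eq:small} give $|Df_{B_j}(p)-A(F(p))|\le2a_j$. Using \eqref{eq:telescope} again, we conclude that
\begin{equation}\label{eq:tangent}
 \tau_F=\tau(A\circ F)\qquad\nu\text{-a.e.\ on }\Omega .
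\end{equation}

\step{Step 6: The image is not singular to $\sigma$.}
Let $\lambda=V_0^{-1}F_\#(\nu\on\Omega)$, a measure of mass at least $3/4$. It is carried by the boxes of each generation, and $\lambda(B)\le\|p_B\|_1$. Let $Z$ be a compact $\sigma$-null set, and let $Z_j$ be the union of the boxes of generation $j$ which meet $Z$. Then
\[
 \lambda(Z)\le\lambda(Z_j)\le\sigma_{B_0}(Z_j)+d_j ,
\]
and $\sigma(Z_j)\to0$ by \eqref{eq:small}. So the part of $\lambda$ which is singular to $\sigma$ has mass at most $1/4$.

Hence there is a Borel set $E$ with $\sigma(E)>0$ and $\lambda\on E=g\,\sigma\on E$, where $g>0$. Define $\vartheta=1/(V_0\,g\circ F)$ on $\Omega\cap F^{-1}(E)$, and $\vartheta=0$ elsewhere. Then $F_\#(\vartheta\nu)=\sigma\on E$, and \eqref{eq:tangent} gives
\[
 F_\#(\vartheta N)=\tau(A)\,\sigma\on E=T\on E,\qquad
 F_\#\bigl(\vartheta|\tau_F|\nu\bigr)=|\tau(A)|\,\sigma\on E=\|T\|\on E .
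\]

\step{Step 7: The converse.}
Let $F=\lim F_j$ be Lipschitz on $X$, with each $F_j$ defined on a finite cover. Suppose first that $\vartheta$ is Lipschitz on some $X_l$ and has compact support. By Stokes' formula on the finite covers, the currents $F_{j\#}(\vartheta N)$ have boundary mass at most $C\,\Lip(F_j)^{k-1}\int|D\vartheta|\,d\nu$. They converge weakly to $F_\#(\vartheta N)$, which is therefore normal. Such functions $\vartheta$ are dense in $L^1(\nu)$, and $\M(F_\#(\vartheta N))\le\Lip(F)^k\int|\vartheta|\,d\nu$. So $F_\#(\vartheta N)$ is a flat chain for every $\vartheta\in L^1(\nu)$. Flat chains are closed under convergence in mass, and this completes the proof.
\end{proof}

\end{document}
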